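\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{goal}{Goal}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}
\subjclass[2020]{57R30, 37C85, 57R65}

\begin{document}
\title{Rigid foliations with dense leaves in every homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a closed connected manifold of dimension at least six, every cooriented hyperplane field is homotopic to a smooth foliation with dense leaves that is both rigid and infinitesimally rigid. In these dimensions, a rigid foliation of codimension one therefore exists exactly when the Euler characteristic vanishes. To our knowledge, no such foliation was previously known on a sphere, or on any closed simply connected manifold.
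\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A foliation $\F$ of a closed manifold $M$ is rigid if every foliation whose tangent field is $C^\infty$-close to $T\F$ is the image of $\F$ under a diffeomorphism. The linearized condition is the vanishing of $H^1(\F,N\F)$, the leafwise cohomology with coefficients in the normal bundle with its Bott connection \cite{Heitsch}. If this group vanishes, then $\F$ is called infinitesimally rigid.

The supply of examples is small. Hausdorff foliations whose generic leaf $L$ satisfies $H^1(L;\R)=0$ are rigid \cite{Hamilton,ER}. So are certain foliations coming from hyperbolic toral automorphisms \cite{GS,EN} and from higher rank Anosov actions \cite{KS}. Further examples arise by suspending rigid group actions, such as Fuchsian triangle groups \cite{Ghys}, solvable groups acting on the circle \cite{BW} and isometric actions of Kazhdan groups \cite{FM}; see \cite{Asaoka} for a survey. Geudens and Zeiser \cite{GZ} constructed infinitesimally rigid Lie foliations with dense leaves, and showed that such foliations require a non-amenable fundamental group. All these examples have compact leaves or come from homogeneous geometry, and the ambient manifold is produced along with the foliation. For structural stability in dimension three, see \cite{RR,Brunella}.

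Without the rigidity requirement, the manifold can be prescribed. Thurston \cite{Thurston} proved that every hyperplane field on a closed manifold is homotopic to a foliation. Meigniez \cite{Meigniez} showed that in dimension at least four the leaves can be made dense. Their constructions involve free choices of diffeomorphisms of an interval, and give no control over deformations. We ask whether the existence theorem survives when no deformations are allowed.

\begin{goal}
Construct a rigid foliation on a given manifold, in a given homotopy class of hyperplane fields.
\end{goal}

In \S\ref{sec:two}, we fix the terminology and show how a foliation inherits rigidity from a suspension that it contains.

In \S\ref{sec:three}, we construct the transverse dynamics. By a classical theorem of Haefliger, a codimension one foliation of a closed simply connected manifold has a holonomy germ that is trivial on exactly one side. We therefore need a rigid group containing flat germs (see Lemma~\ref{lem:simple}, Prop.~\ref{prop:rigid} and Thm.~\ref{thm:group}).

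\medskip\noindent\textbf{Theorem A.} \emph{There is a finitely generated simple group of smooth circle diffeomorphisms, with nontrivial elements supported in an arc, whose action is locally rigid and infinitesimally rigid. The same rigidity holds for the induced action of a finitely presented group $\Gamma$ that maps onto it and has $H_1(\Gamma;\Z)=H_2(\Gamma;\Z)=0$.}
\medskip

The group is built from M\"obius transformations in the two coordinates $y$ and $2^y$. Its last deformation parameter is removed by the identity $\cosh 2t=2\cosh^2t-1$.

In \S\ref{sec:four}, we show that every manifold under consideration is obtained from a suspension of this action by a controlled modification (see Prop.~\ref{prop:decomp}).

\medskip\noindent\textbf{Theorem B.} \emph{Let $M$ be closed and connected, with $\dim M\ge6$ and $\chi(M)=0$. Then $M$ is obtained from a suspension of the action of $\Gamma$, multiplied by a trivially acting free group, by replacing a product box $A\times I$ with a cobordism from $A$ to $A$ whose fundamental group is generated by either end.}
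\medskip

In \S\ref{sec:five}, we extend the foliation over the cobordism without creating new holonomy. This gives the main result (see Thm.~\ref{thm:main}).

\medskip\noindent\textbf{Theorem C.} \emph{On a closed connected manifold of dimension at least six, every cooriented hyperplane field is homotopic to the tangent field of a smooth foliation $\F$ such that:
\begin{itemize}
\item all leaves of $\F$ are dense,
\item $H^1(\F,N\F)=0$,
\item every smooth foliation $C^1$-close to $\F$ is the image of $\F$ under a smooth diffeomorphism isotopic to the identity.
\end{itemize}}

A closed connected manifold has a hyperplane field if and only if its Euler characteristic vanishes, and it then has a cooriented one. We obtain the following.

\medskip\noindent\textbf{Theorem D.} \emph{A closed connected manifold $M$ of dimension at least six admits a rigid foliation of codimension one if and only if $\chi(M)=0$. In particular, $S^7,S^9,S^{11},\dots$ admit rigid foliations with dense leaves.}
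\medskip

Several ingredients come from earlier work. The Baumslag--Solitar relation is used in the spirit of \cite{CC,BW}, and the base of our suspension is a variant of Kervaire's homology spheres \cite{Kervaire}. Round handles are due to Asimov \cite{Asimov}. Removing a critical circle by pulling back a suspension of an interval diffeomorphism is a device of Thurston and Meigniez \cite{Thurston,Meigniez}. Our contribution is the rigid group, and a way of applying this device that uses only holonomy already present in that group.

Theorem C fails for $S^3$, where Novikov's theorem provides a compact leaf. We leave open the dimensions four and five, as well as the analogous problem in higher codimension. Note that our foliations are not Riemannian.

\section{Background on rigidity and suspension foliations}\label{sec:two}

All objects are smooth unless stated otherwise, and all foliations have codimension one.

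\subsection{Rigidity of foliations and actions}
We call a foliation \emph{$C^1$-rigid} if it has the third property in Thm.~C, where closeness refers to tangent fields. This implies rigidity.

\begin{defi}
Let $\Gamma$ be finitely generated. An action $\rho:\Gamma\to\Diff_+(S^1)$ is \emph{locally rigid} if, for each $\epsilon>0$, every action sufficiently $C^1$-close to $\rho$ on the generators equals $h\rho h^{-1}$ for a smooth diffeomorphism $h$ that is $\epsilon$-close to the identity in the $C^0$-distance. It is \emph{infinitesimally rigid} if $H^1(\Gamma,\mathfrak X(S^1))=0$.
\end{defi}

Cocycles satisfy $c(gh)=c(g)+g_*c(h)$, and the coboundary of a vector field $Z$ is $g\mapsto Z-g_*Z$. Equivalently, $c$ is a cocycle when $g\mapsto\exp(tc(g))\circ\rho(g)$ is an action to first order in $t$.

\subsection{From actions to foliations}
The suspension of $\rho:\pi_1(B)\to\Diff_+(S^1)$ is the circle bundle $(\widetilde B\times S^1)/\pi_1(B)\to B$, foliated by the images of the slices $\widetilde B\times\{t\}$.

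\begin{defi}
Let $X\subset Y$ be subsets of a foliated manifold. We say that $X$ \emph{carries} $Y$ if every point of $Y$ is joined to $X$ by a leafwise path in $Y$, and every leafwise path in $Y$ with endpoints in $X$ is homotopic, within its leaf and with fixed endpoints, to a path in $X$.
\end{defi}

This relation is transitive.

\begin{prop}\label{prop:criterion}
Let $\F$ be a cooriented foliation of a closed manifold $M$. Suppose that $M$ is carried by a compact domain $E'$ on which $\F$ is the suspension of an action $\rho$ over a connected manifold with boundary $B'$. Assume that $\rho$ has dense orbits, and is locally rigid and infinitesimally rigid. Then $\F$ has dense leaves, and is $C^1$-rigid and infinitesimally rigid.
\end{prop}

\begin{proof}
Fix a fiber $S$ of $E'\to B'$. Every leaf meets $S$, and
\begin{equation}\label{eq:paths}
\text{every leafwise path from $S$ to $S$ is homotopic to the lift of a loop in $B'$.}
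\end{equation}
The closure of a leaf is saturated and contains $S$, so it is $M$.

Let $\eta\in\Omega^1(\F,N\F)$ be closed. Solving $\nabla Y=\eta$ along a leafwise path gives an affine map between the normal lines at its endpoints, which depends only on the homotopy class of the path. Lifts of loops in $B'$ thus define an affine action of $\pi_1(B')$ on $\mathfrak X(S)$ with linear part $\rho_*$. It has a fixed vector, since $\rho$ is infinitesimally rigid. By \eqref{eq:paths}, transporting this vector along leafwise paths gives a well-defined smooth section $Y$ with $d_\nabla Y=\eta$.

To prove rigidity, choose a flow $\phi^\tau$ transverse to $\F$ that preserves the fibers of $E'$. Let $\F'$ be $C^1$-close to $\F$. On $E'$ it is the suspension of an action $\rho'$ close to $\rho$. Hence $\rho'=h\rho h^{-1}$, where $h(x)=\phi^{\tau(x)}(x)$ for a small smooth function $\tau$ on $S$.

Given an $\F$-leafwise path $\alpha$ and a small initial value $\tau(0)$, there is a unique continuation $\tau(s)$ such that $\phi^{\tau(s)}(\alpha(s))$ stays in a leaf of $\F'$. On any fixed compact family of paths, this continuation exists, remains small and is homotopy invariant, provided $\F'$ is close enough to $\F$ and $\tau(0)$ is small enough.

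Cover $M$ by the interiors of finitely many compact sets $V_i$, each with a smooth family of leafwise paths $\alpha_{i,x}$ from $S$ to $x\in V_i$. Continuing $\tau$ along them gives smooth functions $\tau_i$ on $V_i$. For $x\in V_i\cap V_j$, apply \eqref{eq:paths} to $\alpha_{i,x}$ followed by the reverse of $\alpha_{j,x}$. The resulting homotopy persists for nearby $x$, so finitely many compact families of homotopies suffice, independently of $\F'$. The equation $\rho'h=h\rho$ now gives $\tau_i=\tau_j$ on overlaps.

We obtain a smooth map $\Phi(x)=\phi^{\tau(x)}(x)$ sending leaves of $\F$ into leaves of $\F'$. It is an immersion on leaves, and transversely it is a composition of $h$ with holonomy maps. So $\Phi$ is a local diffeomorphism that is increasing along the flow lines. The maps $x\mapsto\phi^{s\tau(x)}(x)$, $0\le s\le1$, are then local diffeomorphisms homotopic to the identity, hence diffeomorphisms.
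\end{proof}

\section{A rigid group action on the circle}\label{sec:three}

We use two classical results, see \cite{Navas,Yoccoz}.
\begin{itemize}
\item (Sternberg) On the immediate basin of a hyperbolic fixed point, a smooth diffeomorphism is smoothly conjugate to a linear map of $\R$. In this coordinate, commuting diffeomorphisms and invariant vector fields are linear.
\item (Szekeres--Kopell) A smooth diffeomorphism of $[0,1)$ fixing only $0$ is the time-one map of a unique $C^1$ vector field. This field is smooth on $(0,1)$, and its flow contains every commuting $C^1$ diffeomorphism. The same holds for germs at $0$.
\end{itemize}

\subsection{The group}
Write $S^1=\R\cup\{\infty\}$ with coordinate $y$. Let $G_0\subset\PSL(2,\R)$ be generated by
\[
p(y)=y+1,\quad q(y)=y+\sqrt2,\quad d(y)=2y,\quad e(y)=(3+2\sqrt2)y,\quad s(y)=-1/y.
\]

\begin{lemma}\label{lem:G0}
The group $G_0$ is dense in $\PSL(2,\R)$, perfect, and normally generated by $p$.
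\end{lemma}
\begin{proof}
The closure of $G_0$ contains $s$ and all translations $\tau_a(y)=y+a$, so it is $\PSL(2,\R)$. We have $\tau_as\tau_{1/a}s\tau_a(y)=-a^2/y$. Taking $a=1,\sqrt2,1+\sqrt2$ shows that, modulo the normal closure of $p$, the element $s$ is trivial and $d,e$ are translations. The quotient is therefore abelian and generated by translations. Now $dqd^{-1}=q^2$ shows that it is trivial. Finally, $p=[d,p]$.
\end{proof}

On $\R$ we also use the coordinate $x=2^y\in(0,\infty)$, in which $p(x)=2x$ and $d(x)=x^2$. Set
\[
u(x)=x+1,\qquad l(x)=\frac{x}{x+1},\qquad m=lp^{-1}u^{-1},\qquad k=m^{-1}dm.
\]
For $x>1$, we have $m(x)=(x-1)/(x+1)$ and $k(x)=(x+1/x)/2$, and
\begin{equation}\label{eq:identities}
plup=ul,\qquad kd=u^{-1}pdk.
\end{equation}

In the coordinate $y$, the displacement of $u$ is $\log_2(1+2^{-y})$. It decays exponentially, with all derivatives, as $y\to+\infty$. So there is a smooth local diffeomorphism $\hat u$ near $\infty$ that equals $u$ for $y\gg0$ and the identity for $y\ll0$. Likewise, let $\hat l$ equal $l$ for $y\ll0$ and the identity for $y\gg0$. In the chart $z=-1/y$, the map $\hat u$ moves the points $z<0$ to the right, and $\hat l$ moves the points $z>0$ to the left.

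Fix a small dyadic number $\varepsilon>0$, and let $\theta\in G_0$ be the map $z\mapsto z-\varepsilon$. The commutator
\[
w=\hat u\,(\theta\hat l\theta^{-1})\,\hat u^{-1}(\theta\hat l\theta^{-1})^{-1}
\]
is the identity outside $-\varepsilon\le z\le0$. It equals $\hat u$ near $z=0$ and $\theta\hat l^{-1}\theta^{-1}$ near $z=-\varepsilon$. Extend it by the identity to $S^1$, and define
\[
G=\langle G_0,\ wG_0w^{-1}\rangle,\qquad v=wsw^{-1}s^{-1},\qquad \bar v=\theta^{-1}v^{-1}\theta.
\]
The element $v\in G$ is supported in two small arcs and moves points in both directions. Near $\infty$, we have $v=\hat u$ and $\bar v=\hat l$. Consequently, on any given compact subset of $\R$,
\begin{equation}\label{eq:words}
u=p^{-j}v^{2^j}p^j,\qquad l=p^j\bar v^{2^j}p^{-j}\qquad\text{for large }j.
\end{equation}
We call an element of $G$ a \emph{bump} if it is the identity on some open arc.

\begin{lemma}\label{lem:simple}
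The group $G$ is simple. It contains a bump with a hyperbolic fixed point.
\end{lemma}
\begin{proof}
By \eqref{eq:identities} and \eqref{eq:words}, $p^2$ agrees on an arc with a product of conjugates of $v^{\pm1}$. So $p^2$ is a product of bumps. By Lemma~\ref{lem:G0} and $dpd^{-1}=p^2$, so is every element of $G_0$. As $wgw^{-1}g^{-1}$ is a bump for each generator $g$ of $G_0$, the bumps generate $G$. Also, $G$ is perfect, being generated by two perfect groups.

We conclude with Higman's commutator argument. Let $N\ne1$ be normal, and let $g\in N$ move an arc off itself. Bumps $a,b$ supported in this arc satisfy $[a,b]=[[a,g],b]\in N$. Conjugating by $G_0$, we see that two bumps commute modulo $N$ whenever they are the identity on a common arc. By density of $G_0$, some conjugate of $g$ sends a point of one prescribed open arc into another. So any two bumps commute modulo $N$. Thus $G/N$ is abelian and perfect, hence trivial.

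For large $j$, the bump $d^{-1}v^{-j}dv$ equals $x\mapsto\sqrt{(x+1)^2-j}$ near $x=(j-1)/2$. This is a hyperbolic fixed point.
\end{proof}

\subsection{Local relations}
Let $\mathbb F$ be the free group on the ten generators of $G$, and let $\rho:\mathbb F\to G$ be the projection. We represent the elements above by fixed words, denoted by the same letters. We consider homomorphisms $\rho':\mathbb F\to\Diff_+(S^1)$, writing $g'=\rho'(g)$, and cocycles $c:\mathbb F\to\mathfrak X(S^1)$ for $\rho$.

To \emph{impose} a relation $r\in\ker\rho$ is to require $r'=\mathrm{id}$ and $c(r)=0$. Throughout, statements about $\rho'$ and $c$ are meant to hold after imposing finitely many relations, and for $\rho'$ in a sufficiently small $C^1$-neighborhood of $\rho$.

\begin{lemma}\label{lem:local}
Suppose that $r\in\mathbb F$ acts trivially on a neighborhood $O$ of a compact set $K$. Then $r'=\mathrm{id}$ and $c(r)=0$ on $K$.
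\end{lemma}
\begin{proof}
By compactness, it suffices to treat a fixed neighborhood of a point $t\in K$. By Lemma~\ref{lem:simple} and density of $G_0$, there are bumps $a_1,a_2$ supported in $O$ with attracting hyperbolic fixed points $t_1\neq t_2$, such that $t$ and $t_2$ lie in the immediate basin of $t_1$. Impose the relations $[r,a_1]$ and $[r,a_2]$.

The points $t_i$ persist as isolated fixed points $t_i'$ of $a_i'$. Since $r'$ commutes with $a_i'$ and is close to the identity on $O$, it fixes $t_1'$ and $t_2'$. On the immediate basin of $t_1'$, it is linear in the Sternberg coordinate and has a second fixed point. So it is the identity there.

Similarly, $c(r)$ is invariant under $a_1$ and $a_2$ on $O$. It is thus linear on the immediate basin of $t_1$ and vanishes at $t_2$, so it vanishes on that basin.
\end{proof}

Thus any identity between words that holds near a compact set persists on that set, both for $\rho'$ and to first order along $c$.

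\subsection{Rigidity}

\begin{prop}\label{prop:rigid}
For every sufficiently large finite set $R\subset\ker\rho$, the action of $\mathbb F/\langle\!\langle R\rangle\!\rangle$ is locally rigid and infinitesimally rigid. In particular, so is the action of $G$.
\end{prop}
\begin{proof}
Impose the relations
\begin{gather*}
pq=qp,\quad de=ed,\quad dpd^{-1}=p^2,\quad dqd^{-1}=q^2,\quad epe^{-1}=p^3q^2,\quad eqe^{-1}=p^4q^3,\\
sds^{-1}=d^{-1},\quad ses^{-1}=e^{-1},\quad s^2=(sp)^3=1.
\end{gather*}

\step{1} We conjugate $\rho'$ to $\rho$ on the generators of $G_0$.

The map $d'$ has exactly two fixed points $0'$ and $\infty'$. Being conjugate to its square, $p'$ has rotation number zero. Its fixed set is nonempty, closed and $d'$-invariant, and does not contain $0'$. So it is $\{\infty'\}$.

Cut the circle at $\infty'$, and let $X$ be the Szekeres field of $p'$ at one end. Then $q'$ is its time-$\beta$ map for some $\beta>0$. The maps $d',e'$ fix $0'$ and $\infty'$. By uniqueness of Szekeres fields, $d'_*X=2X$ and $e'_*X=(3+2\beta)X$. The relation for $eqe^{-1}$ gives $(3+2\beta)\beta=4+3\beta$, so $\beta=\sqrt2$. Let $h(y)$ be the image of $0'$ under the time-$y$ map of $X$, and set $h(\infty)=\infty'$. This homeomorphism is a diffeomorphism on $\R$, and conjugates $p,q,d,e$ to $p',q',d',e'$.

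The map $h^{-1}s'h$ conjugates $d,e$ to their inverses. Since $d,e$ generate a dense group of dilations, it has the form $y\mapsto-c_\pm/y$ on $\pm y>0$. The relation $s^2=1$ gives $c_+=c_-$, and $(sp)^3=1$ gives $c_\pm=1$. So $h=s'hs^{-1}$, which shows that $h$ is a diffeomorphism at $\infty$ too. Finally, $h$ is monotone and $h(g(0))=g'(0')$ for words $g$ in the generators of $G_0$. As the orbit of $0$ is dense, $h$ tends uniformly to the identity as $\rho'\to\rho$.

\step{2} We show that $c$ is a coboundary on the generators of $G_0$.

We first subtract coboundaries of smooth vector fields on $\R$. As $p$ acts freely and properly on $\R$, we can arrange that $c(p)=0$. Then $c(q)$ is periodic. Since $\sqrt2$ is Diophantine, Fourier series allow us to arrange also that $c(q)=\beta\partial_y$ with $\beta$ constant. The relations now make $c(d)$ invariant under $p^2$ and $q^2$, hence constant. Subtracting the coboundary of a constant field gives $c(d)=0$. Then $c(e)$ is $d$-invariant, so $c(e)=\mu y\partial_y$. With $\kappa=3+2\sqrt2$, the relations for $epe^{-1}$ and $eqe^{-1}$ read
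\[
\kappa\mu=2\beta,\qquad \kappa\beta+\sqrt2\kappa\mu=3\beta.
\]
Thus $\beta=\mu=0$.

On $\R\setminus\{0\}$, the field $c(s)$ is now invariant under $d$ and $e$, so it is $\mu_\pm y\partial_y$ on $\pm y>0$. The relation $s^2=1$ gives $\mu_+=\mu_-$, and then $0=c((sp)^3)=-\mu_+(y^2+y+1)\partial_y$. Hence the original cocycle is the coboundary of a field $Z$ on $\R$. The equation $Z=c(s)+s_*Z$ extends $Z$ smoothly over $\infty$.

\medskip
From now on, we assume that $g'=g$ and $c(g)=0$ for the generators $g$ of $G_0$. After conjugation, $\rho'$ is still $C^0$-close to $\rho$. The conclusion of Lemma~\ref{lem:local} remains valid, since we can apply it beforehand to slightly larger compact sets.

\step{3} On a fixed neighborhood of $\infty$, the maps $v'$ and $\bar v'$ are obtained from $\hat u$ and $\hat l$ by replacing $u$ and $l$ with
\[
u_a(x)=x+a,\qquad l_b(x)=\frac{x}{1+bx},
\]
for some $a,b$ close to $1$.

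Near $\infty$, we have $pvp^{-1}=v^2$ and $[v,qvq^{-1}]=1$. Fix a large $y_0$. By Lemma~\ref{lem:local}, these identities hold for $v'$ on $|y|\ge y_0$, and $v'=\mathrm{id}$ on $[-y_0-1,-y_0]$. The first identity reads
\begin{equation}\label{eq:BS}
v'(y-1)+1=v'(v'(y)),\qquad |y|\ge y_0.
\end{equation}
So if $v'$ fixes such a point $y$, then it fixes $y-1$. It follows that $v'=\mathrm{id}$ on $(-\infty,-y_0]$. Also, $v'(y)>y$ for $y\ge y_0-1$, since this holds on $[y_0-1,y_0]$.

Let $X=f(y)\partial_y$ be the Szekeres field of the germ of $v'$ at $+\infty$. The two identities give $p_*X=2X$ and $q_*X=\mu X$ for some $\mu>0$. Thus $2^yf(y)$ is positive and $1$-periodic, and translation by $\sqrt2$ multiplies it by a constant. This constant must be $1$, so $2^yf(y)$ is constant. This means that $X=a\partial_x$, so $v'=u_a$ near $+\infty$. Equation \eqref{eq:BS} extends the equality to $y\geq y_0$. The argument for $\bar v'$ follows by the reflection $y\mapsto-y$.

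\step{4} On a fixed neighborhood of $\infty$, the fields $c(v)$ and $c(\bar v)$ are first order variations of the families in Step 3.

On the negative side, we have $p_*c(v)=2c(v)$, and $c(v)$ vanishes on $[-y_0-1,-y_0]$. So it vanishes on $(-\infty,-y_0]$, and is flat at $\infty$. On the positive side, write $c(v)=F(x)\partial_x$. Flatness gives $F''(x)=O(x^{-1}\log^{-2}x)$. Put $\lambda=2^{\sqrt2}$ and $\Delta_tF(x)=F(x-t)-F(x)$. For $x$ larger than a constant independent of $c$, the two identities give
\begin{equation}\label{eq:lin}
2F(x/2)=F(x)+F(x-1),\qquad \Delta_\lambda F=\Delta_1\big(\lambda F(\cdot/\lambda)\big).
\end{equation}
The function $\Psi(x)=\sum_{j\ge1}F''(x+j)$ tends to zero, and $\Delta_1\Psi=F''$. Differentiating the first equation twice and summing over the points $x+2j$ yields $\Psi(x)=\frac12\Psi(x/2)$. The second equation yields
\[
\Delta_1\Delta_\lambda\big(\Psi-\lambda^{-1}\Psi(\cdot/\lambda)\big)=0.
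\]
A periodic function tending to zero vanishes, so $\Psi(x)=\lambda^{-1}\Psi(x/\lambda)$. Hence $x\Psi(x)$ is invariant under dilation by $2$ and by $\lambda$, and equals a constant $C$. It follows that
\[
F(x)=C\big((x-1)\log(x-1)-x\log x\big)+C_1x+C_2.
\]
The first equation in \eqref{eq:lin} becomes $2C\log2=C_1(x-1)$. So $F$ is constant, as claimed. Again, $\bar v$ is treated by reflection.

\step{5} We show that $a=b=1$, and that the variations in Step 4 vanish.

On compact subsets of $\R$, the perturbations of the words \eqref{eq:words} are $u_a$ and $l_b$. By Lemma~\ref{lem:local}, the identities \eqref{eq:identities} hold near $x=2$ with $u_a,l_b$ in place of $u,l$. Both sides are rational in $x$, so we may evaluate them at $x=0$. The first identity gives $2a/(1+ab)=a$, that is, $ab=1$.

In the coordinate $\xi=x/a$, the maps $u_a,l_b,p$ take their unperturbed form, while $d(\xi)=a\xi^2$. With $k_a(\xi)=m^{-1}(a\,m(\xi)^2)$, the second identity becomes
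\[
k_a(a\xi^2)=2a\,k_a(\xi)^2-1.
\]
Taking reciprocals and setting $\xi=0$ gives
\[
t=\frac{t^2}{2a-t^2},\qquad\text{where } t=\frac1{k_a(0)}=\frac{1-a}{1+a}.
\]
This equation has a simple root at $a=1$. So $(1,1)$ is an isolated, nondegenerate solution of our two equations. This proves $a=b=1$. The same computation to first order shows that the variations of $a$ and $b$ vanish.

\step{6} We conclude that $\rho'=\rho$ and $c=0$.

Call a germ at $t$ \emph{pinned} if it is the germ of a word $g$ such that $g'=g$ near $t$ and $c(g)=0$ near $g(t)$, on neighborhoods independent of $\rho'$ and $c$. By Lemma~\ref{lem:local}, this does not depend on the word. Pinned germs are closed under composition and inversion. They include all germs of elements of $G_0$ and, by Steps 3--5, all germs of $\hat u$ and $\hat l$. So they include all germs of $w$, and hence of the ten generators. Compactness of $S^1$ finishes the proof.
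\end{proof}

\subsection{A central extension}
We now identify $S^1$ with $\R/\Z$ through $y=\tan\pi t$. Fix a closed arc $I$ near which $v$ is the identity.

\begin{thm}\label{thm:group}
There are a finitely presented group $\Gamma$, a surjection $\Gamma\to G$ and an element $\gamma\in\Gamma$ mapping to $v$, with the following properties.
\begin{enumerate}
\item $H_1(\Gamma;\Z)=H_2(\Gamma;\Z)=0$, and $\gamma$ normally generates $\Gamma$.
\item The action of $\Gamma$ lifts to $\R$, and $\gamma$ acts on the preimage of $I$ by $t\mapsto t+1$.
\item For every finitely generated group $\Pi$, the action of $\Pi\times\Gamma$ through $\Gamma$ is locally rigid and infinitesimally rigid.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\zeta(t)=t+1$. Take the lift $\tilde s(t)=t+\frac12$ and the lift $\tilde p$ with fixed points. The displacement of $\tilde p$ lies in $[0,\frac12)$, so $(\tilde s\tilde p)^3=\zeta^2$. We also have $\tilde s^2=\zeta$ and $\tilde p=[\tilde d,\tilde p]$. It follows that $\zeta$ is a product of commutators of lifts of elements of $G$.

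Take $R$ as in Prop.~\ref{prop:rigid}, containing the corresponding product of commutators in $\mathbb F$. By Lemma~\ref{lem:simple}, we can enlarge $R$ so that $\Gamma_1=\mathbb F/\langle\!\langle R\rangle\!\rangle$ is perfect and normally generated by $v$. Let $\Gamma$ be the universal central extension of $\Gamma_1$. It is finitely presented, and $H_1(\Gamma;\Z)=H_2(\Gamma;\Z)=0$. In particular $H^2(\Gamma;\Z)=0$, so the action lifts to $\R$.

The kernel of $\Gamma\to\Gamma_1$ contains an element acting as $\zeta$. So $v\in\Gamma_1$ has a preimage $\gamma$ satisfying (2). The quotient of $\Gamma$ by the normal closure of $\gamma$ is abelian and perfect, hence trivial.

The kernel of $\Pi\times\Gamma\to\Gamma_1$ is finitely generated and commutes with $\Gamma$. Apply the argument of Lemma~\ref{lem:local} to its generators, using the hyperbolic fixed points $y=0$ of $d$ and $y=1$ of $pdp^{-1}$. The basin of the first is the complement of a point. Hence nearby actions and all cocycles factor through $\Gamma_1$, and (3) follows from Prop.~\ref{prop:rigid}.
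\end{proof}

\section{Decomposing a manifold into a suspension and a cobordism}\label{sec:four}

From now on, $M$ is closed and connected, $n=\dim M\ge6$ and $\chi(M)=0$. We often use that removing a subcomplex of codimension at least three from a manifold changes neither $\pi_0$ nor $\pi_1$.

\subsection{The decomposition}
Let $K\subset M$ be a wedge of circles such that $\Pi=\pi_1(K)$ maps onto $\pi_1(M)$. Let $\mathfrak o$ be the restriction to $K$ of the orientation line bundle of $M$. For $j\ge3$, let $K_j$ be the $j$-dimensional $1$-handlebody with spine $K$ and orientation bundle $\mathfrak o$. Thus $K_j\times[0,1]\cong K_{j+1}$, and $K_n$ is a regular neighborhood of $K$ in $M$. Put
\[
A=K_{n-2}\times S^1.
\]

\begin{prop}\label{prop:decomp}
There is a closed connected $(n-1)$-manifold $B\supset A$ with $\pi_1(B)=\Pi\times\Gamma$, such that $K_{n-2}$ gives the factor $\Pi$, the circle factor of $A$ represents $\gamma$, and the following holds. Let $E\to B$ be the suspension of the action of $\Pi\times\Gamma$. It contains $A\times I$, foliated by the slices $A\times\{t\}$. Then
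\[
M\cong X\cup W,\qquad X=E\setminus\Int(A\times I),
\]
where $W$ is a cobordism from $A$ to $A$ with side boundary $\partial A\times I$ and $\chi(W)=\chi(A)$. For both ends, the map $\pi_1(A)\to\pi_1(W)$ is onto and kills the circle factor.
\end{prop}
\begin{proof}
\step{1} We construct $B$.

Attach $1$-handles and $2$-handles to $A\times[0,1]$ along $A\times\{1\}$ to obtain an $n$-manifold $T_2$ with fundamental group $\Pi\times\Gamma$, in which the circle factor represents $\gamma$. Choose the framings so that the tangent bundle stays stably isomorphic to the pullback of $\mathfrak o$.

Let $\widehat T_2$ be the cover corresponding to $\Gamma$. As $T_2$ is homotopy equivalent to a finite $2$-complex and $\Gamma$ is perfect, there is an exact sequence
\[
0\to H_2(\widehat T_2)\to C_2\to C_1\to C_0\to\Z\to0,
\]
where the $C_i$ are finitely generated free $\Z\Pi$-modules. The module $\Z$ has a finite free resolution of length at most one. By Schanuel's lemma, $H_2(\widehat T_2)$ is finitely generated and stably free. After adding trivial $2$-handles, it is free.

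Since $H_2(\Gamma;\Z)=0$, Hopf's theorem shows that all classes in $H_2(\widehat T_2)$ are spherical. By general position, a basis is represented by disjoint embedded $2$-spheres in $\partial T_2$ that miss $A\times\{0\}$. Their normal bundles are stably trivial of rank at least three, hence trivial. Attach $3$-handles along them. The resulting manifold $T$ has fundamental group $\Pi\times\Gamma$, and its cover $\widehat T$ corresponding to $\Gamma$ is acyclic. Set $B=\partial T$. Since $T$ has a spine of codimension at least three, $\pi_1(B)=\pi_1(T)$.

\step{2} We embed $X$ in the double of $K_n$.

By Thm.~\ref{thm:group}(2), the suspension over $T$ is a trivial circle bundle $T\times S^1$. In its fundamental group $\Pi\times\Gamma\times\Z$, the circle factor of $A\times I$ represents $(1,\gamma,\pm1)$. Glue
\[
V=(T\times S^1)\cup_{A\times I}(K_{n-2}\times I\times D^2).
\]
Killing $(1,\gamma,\pm1)$ makes $\gamma$ central. As $\Gamma$ is perfect and normally generated by $\gamma$, it kills $\Gamma$, and then also $\Z$. So $\pi_1(V)=\Pi$. The universal cover of $V$ is the union of $\widehat T\times S^1$ and a contractible space. Their intersection is homotopy equivalent to a circle, and its inclusion in $\widehat T\times S^1$ is a homology equivalence. By Mayer--Vietoris, the universal cover is contractible, so $V\simeq K$. Moreover,
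\[
\partial V=X\cup W_1,\qquad W_1=\partial K_{n-1}\times D^2,
\]
and the same computation gives $\pi_1(\partial V)=\Pi$.

The complement of a regular neighborhood of $K$ in $V$ is therefore an $h$-cobordism. The Whitehead group of a free group vanishes \cite{Stallings}, so the $s$-cobordism theorem gives $V\cong K_{n+1}$. Hence $\partial V$ is the double of $K_n$.

\step{3} We construct $W$.

Homotopic embeddings of $K$ in $\partial V$ are isotopic. So we may assume that one half $H\cong K_n$ of the double lies in $\Int W_1$, with $\pi_1(H)=\pi_1(W_1)=\Pi$. Identify the other half with $K_n\subset M$. Then $M\cong X\cup W$, where
\[
W=(W_1\setminus\Int H)\cup(M\setminus\Int K_n).
\]
Van Kampen's theorem gives $\pi_1(W)=\pi_1(M)$ and the assertions about the two ends. Finally, $\chi(W)-\chi(A)=\chi(M)-\chi(E)=0$.
\end{proof}

\subsection{Round functions}
Call a compact manifold $L$ \emph{simple} if $L$ and $\partial L$ are connected and $\pi_1(\partial L)\to\pi_1(L)$ is onto.

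A \emph{round function} is a Morse--Bott function $f:W\to I$ that equals the projection near $\partial W=\partial(A\times I)$, and whose critical set consists of finitely many circles on distinct levels. A critical circle of index $j$ determines a round handle, that is, a bundle over the circle with fiber $D^j\times D^{n-1-j}$. Its attaching submanifold is an $S^{j-1}$-bundle over the circle, lying in the level $L$ just below.

\begin{defi}
The critical circle is \emph{thin from below} if $2\le j\le n-3$ and its attaching submanifold is a connected sum $\Theta\#\Sigma$, formed along an arc in $L$, where:
\begin{itemize}
\item $\Theta$ bounds a small disk bundle in a rank $j$ subbundle of the normal bundle of a circle $c\subset L$;
\item $\Sigma\subset L$ is a $j$-sphere disjoint from this disk bundle, and $\pi_1(\partial L)\to\pi_1(L\setminus\Sigma)$ is onto;
\item the projections of $\Theta\#\Sigma$ to $c$ and to the critical circle are homotopic, under an identification of these circles.
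\end{itemize}
It is \emph{thin from above} if this holds for $-f$, and \emph{thin} if it is one of the two.
\end{defi}

Suppose that the critical circles of $f$ are oriented. Extend a gradient-like field for $f$ to a field $\xi$ on $M$ that is positively transverse to the foliation on $X$. Near each critical circle, add a field tangent to the levels that extends its positive tangent field. The result $\nu_f$ vanishes nowhere. Its homotopy class depends only on $f$ and the orientations.

\begin{prop}\label{prop:round}
Let $\nu$ be a nowhere vanishing vector field on $M$. There is a round function $f$ on $W$, with oriented critical circles, such that:
\begin{enumerate}
\item all regular levels are simple and all critical circles are thin;
\item on the levels over some interval $I_*\subset\Int I$ of regular values, the circle factor of $\partial A$ is null-homotopic;
\item $\nu_f$ is homotopic to $\nu$.
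\end{enumerate}
\end{prop}
\begin{proof}
\step{1} We choose a Morse function.

Both ends of $W$ are connected and $\pi_1$-surjective. By elimination of handles \cite{Wall}, $W$ has a Morse function with indices in $[2,n-2]$, whose critical values are distinct and ordered by index. Attaching a handle of index between $2$ and $n-3$ preserves simplicity of the level. Arguing from both ends, all levels are simple. A level above the points of index $2$ and below those of index $n-2$ has fundamental group $\pi_1(W)$. This gives (2).

In a thin tube of gradient lines running from bottom to top, we can insert a cancelling pair of indices $j,j+1$, with $2\le j\le n-3$, at any two prescribed levels in this order. The levels in between change by connected sum with $S^j\times S^{n-1-j}$. So simplicity and (2) are preserved.

\step{2} We match the critical points.

A \emph{match} consists of a point of index $j+1$ and a point of index $j$ at a higher level. Consider an unmatched point of index $i$.
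\begin{itemize}
\item If $i+2\le n-2$, insert a pair of indices $i+1,i+2$ below all critical levels. Match our point with the new point of index $i+1$. This replaces it with an unmatched point of index $i+2$.
\item If $i-2\ge2$, insert a pair of indices $i-2,i-1$ above all critical levels. Match our point with the new point of index $i-1$. This replaces it with an unmatched point of index $i-2$, above all previous critical points.
\end{itemize}
First lower all odd unmatched indices to $3$. Then raise the unmatched indices $2$ to $4$, which is possible as $n\ge6$. Finally, lower all even unmatched indices to $2$. The unmatched points of index $2$ now lie above those of index $3$. They are equal in number because $\chi(W)=\chi(A)$, so we can match them.

For each match, with index $j+1$ at level $t$ and index $j$ at level $t'>t$, insert a cancelling pair with index $j$ at $t$ and index $j+1$ at $t'$. Each critical level now has the following form, for $f$ or for $-f$: a trivial $j$-handle and, disjointly, a $(j+1)$-handle along a sphere $\Sigma$ are attached to a level $L$, with $2\le j\le n-3$.

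Moreover, $\pi_1(\partial L)\to\pi_1(L\setminus\Sigma)$ is onto. For $j\le n-4$, this is general position. For $j=n-3$, the space $L\setminus\Sigma$ is the complement of a circle in the result of surgery on $\Sigma$. That manifold is simple, since its connected sum with $S^j\times S^{n-1-j}$ is the next level.

\step{3} We form round handles, following \cite{Asimov}.

Take a standard $D^j\times c$ in a small ball of $L\setminus\Sigma$, and put $\Theta=S^{j-1}\times c$. Divide $c$ into two arcs $c_1,c_2$. A round handle attached along $\Theta$ with the product framing splits into a trivial $j$-handle over $c_1$ and a $(j+1)$-handle over $c_2$. The attaching sphere $\Sigma_0$ of the latter is trivial, together with its framing. Indeed, $c_2$ can be pushed into the boundary of the first handle, where $\Sigma_0=\partial(D^j\times c_2)$.

Our $(j+1)$-handle can thus be isotoped so as to be attached along $\Sigma_0\#\Sigma$. It then forms, with the trivial $j$-handle, a round handle attached along $\Theta\#\Sigma$. Doing this at each critical level gives a round function satisfying (1) and (2). Orient its critical circles arbitrarily.

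\step{4} We adjust the homotopy class.

Let $b$ be an embedded oriented loop in a regular level outside $I_*$. A small neighborhood of $b$ in $W$ is a bundle over $b$ with fiber $D^{n-2}\times[0,1]$. Insert a cancelling pair of indices $2,3$ in every fiber. The model can be taken invariant under a reflection, so $b$ need not preserve orientation. This creates two critical circles. The first is thin from below with $j=2$, and the second is thin from above with $j=n-4$; in both cases $\Sigma$ is a trivial sphere. The new levels are simple.

If both circles are oriented like $b$, then the class of $\nu_f$ is unchanged. Indeed, a field in the direction of $b$ prevents zeros throughout the birth of the pair. Now reverse the orientation of one circle. The linear homotopy between the two resulting fields vanishes exactly along this circle at time $\frac12$, and it does so transversely. Their primary difference is thus Poincar\'e dual to $\pm[b]\in H_1(M;\Z)$. Loops in the level represent all of $H_1(M;\Z)$. So we can arrange that $\nu_f$ and $\nu$ are homotopic over the $(n-1)$-skeleton.

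After a homotopy, the two fields differ only in a ball, by an element of $\pi_n(S^{n-1})=\Z/2$. If this element is nonzero, repeat the operation with a small standard circle $b$ in a ball $\R^n\subset M$. The change in $\pi_n(S^{n-1})$ is the Pontryagin class of the zero circle in $\R^n\times[0,1]$. The derivative of the homotopy takes the time direction to the tangent of the circle, and acts by a constant Hessian in its standard normal frame. So the induced framing differs from the bounding one by the moving frame of a plane circle. This loop generates $\pi_1(SO(n))$, so the change is nonzero. This proves (3).
\end{proof}

\section{Constructing rigid foliations with dense leaves}\label{sec:five}

The levels of $f$ and the suspension on $X$ form a foliation of $M$ that is singular along the critical circles. We now remove these circles.

\subsection{Removing a critical circle}
Let $J$ be a closed interval of values of $f$ containing one critical value, in its interior. Assume that the critical circle is thin from below, and let $L$ be the bottom level of $f^{-1}(J)$.

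Put $O=S^1\times D^{n-2}$, and let $P$ be a $2$-handle attached to $O$ along a longitude, so that $O\cup P$ is a ball. Form the boundary connected sum $L^+=L\natural O$, away from $P$. Let $\psi$ be a diffeomorphism of $J$, supported in its interior, that moves points in both directions. Let $O_\psi$ be its suspension over $O$, with fiber $J$. Finally, let $J'\subset J$ be a short closed interval containing the top endpoint and disjoint from the support of $\psi$. Set
\begin{equation}\label{eq:N}
N=f^{-1}(J)\cup O_\psi\cup(P\times J'),
\end{equation}
with the last piece foliated by the slices $P\times\{t\}$. This gives a foliation of $N$ that is singular along one circle. Its leaves have boundary, and we denote the union of their boundaries by $\partial_vN$.

\begin{lemma}\label{lem:remove}
For either orientation of the critical circle, $N$ has a nonsingular cooriented foliation that agrees with the given one near $\partial N$, and such that:
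\begin{enumerate}
\item $\partial_vN$ carries $N$;
\item a positively transverse field is homotopic, relative to $\partial N$, to the field $\nu_f$ defined by that orientation.
\end{enumerate}
\end{lemma}
\begin{proof}
\step{1} We fix a model for the suspension.

Choose a nondecreasing smooth function $\beta:\R\to[0,1]$ that equals $0$ near $-\infty$, equals $1$ near $+\infty$, and has $\beta'>0$ on $[0,1]$. For $\sigma\in\R$, put
\[
\varphi_\sigma=\sum_{i\in\Z}\big(\beta(\sigma-i+1)-\beta(\sigma-i)\big)\psi^i,\qquad \psi_\sigma=\varphi_0^{-1}\varphi_\sigma.
\]
These are diffeomorphisms of $J$, with $\psi_0=\mathrm{id}$ and $\psi_{\sigma+1}=\psi_\sigma\psi$. The derivative $\partial_\sigma\psi_\sigma(t)$ has the sign of $\psi(t)-t$. The graphs of $\sigma\mapsto\psi_\sigma(t)$ foliate $\R/\Z\times J$ with holonomy $\psi$. This foliation is defined by a form $dt-a(\sigma,t)\,d\sigma$, where $a(\sigma,t)$ has the sign of $\psi(t)-t$.

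Choose a map $\sigma:L^+\to\R/\Z$ that is zero near $L$ and has degree one on the core of $O$. We identify $O_\psi$ with $O\times J$, foliated by the pullback of this model. Extend $f$ to $N$ by the coordinate $t$.

\step{2} We reroute the round handle through $O$.

Raise the critical value into the interior of $J'$. The level just below it is now $L^+\cup P$, and the attaching submanifold is $\Theta\#\Sigma\subset L$. The core of $O$ is null-homotopic in $(L^+\cup P)\setminus\Sigma$. So $c$ is isotopic there to a circle $c^+\subset L^+$ on which $\sigma$ has degree one. The isotopy may be taken to fix $\Sigma$ and the connecting arc. After shrinking $\Theta$ towards $c$, it carries the attaching submanifold into $L^+$. We keep the notation $\Theta\#\Sigma$ for the image.

Realize this isotopy by changing the gradient-like field $\xi$ above the bottom of $J'$. The descending manifold now runs down through $L^+\times(J\setminus J')$. We can therefore lower the critical value to any $t_0$ with $\psi(t_0)\neq t_0$. These deformations of $f$ and $\xi$ are fixed near $\partial N$, and preserve the homotopy class of $\nu_f$.

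Let $C$ be the closure of $f^{-1}(J\setminus J')$ for the new function $f$. It is a cobordism given by one round handle attached to $L^+$. By thinness, we can homotope $\sigma$ in the interior of $L^+$ so that it equals the projection to the critical circle on the attaching region. Extend $\sigma$ to $C$, constant along the lines of $\xi$ and equal to the bundle projection on the round handle. Define
\[
\omega=df-a(\sigma,f)\,d\sigma\quad\text{on }C,\qquad \omega=df\quad\text{over }J'.
\]
This form is integrable, being the pullback of a $1$-form on a surface. Away from the critical circle, $\omega(\xi)>0$. Along it, $\omega=-a(\sigma,t_0)\,d\sigma\ne0$. So $\omega$ defines a nonsingular foliation, equal to the given one near $\partial N$.

Since $\psi$ moves points in both directions, we can choose $t_0$ so that $\omega$ is positive on the oriented critical circle. Then $\omega(\nu_f)>0$, provided that the added field has small support. This proves (2).

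\step{3} We prove (1).

Over $J'$, the leaves are diffeomorphic to the top level of the original cobordism, which is simple. It remains to treat $C$. Let $L^\circ$ be the complement in $L^+$ of a tubular neighborhood of $\Theta\#\Sigma$. Then $C$ is the union of a suspension over $L^\circ$ and a bundle over the critical circle with fiber
\[
Q=\{(x_-,x_+)\in\R^j\times\R^{n-1-j}:\ |x_-||x_+|\le\delta,\ \ t_0-|x_-|^2+|x_+|^2\in J\setminus \Int J'\}.
\]
Lift the latter piece to $\R\times Q$, where the leaves are the sets $f=\psi_\sigma(t)$. If $\psi(t)=t$, the leaf is $\R$ times a regular level of $Q$. Otherwise, $\sigma\mapsto\psi_\sigma(t)$ is a diffeomorphism onto an open interval, and the leaf projects diffeomorphically onto the part of $Q$ over that interval.

Each leaf is thus contractible, or a product of an open interval with $S^{j-1}\times D^{n-1-j}$ or $D^j\times S^{n-2-j}$. In all cases its boundary is $S^{j-1}\times S^{n-2-j}\times\R$. As $2\le j\le n-3$, this boundary is connected and $\pi_1$-surjective. So leafwise paths can be pushed into the suspension over $L^\circ$.

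It now suffices to show that $\pi_1(\partial L^+)\to\pi_1(L^\circ)$ is onto, since homotopies in $L^\circ$ lift to the leaves. For $j\le n-4$, this follows from general position and simplicity of $L^+$. For $j=n-3$, let $Y$ be a regular neighborhood of $c^+$ and the connecting arc, containing $\Theta$. The fundamental group of $Y\setminus(\Theta\#\Sigma)$ is generated by a parallel of $c^+$ and a meridian. Both can be taken in $\partial Y\setminus\Sigma$. By van Kampen's theorem, $\pi_1(L^\circ)$ is generated by $\pi_1(L^+\setminus(Y\cup\Sigma))=\pi_1(L^+\setminus\Sigma)$. By thinness, this group is generated by $\pi_1(\partial L^+)$.
\end{proof}

The lemma applies equally to circles that are thin from above, with $J'$ at the bottom of $J$.

\subsection{The main result}
It remains to find the pieces $O_\psi$ and $P\times J'$ inside $M$.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\ge6$, and let $\nu$ be a nowhere vanishing vector field on $M$. There is a cooriented foliation $\F$ of codimension one whose positive normal field is homotopic to $\nu$, and which has dense leaves, is $C^1$-rigid and satisfies $H^1(\F,N\F)=0$.
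\end{thm}
\begin{proof}
Write $M=X\cup W$ as in Prop.~\ref{prop:decomp}, and take $f$ and $I_*$ from Prop.~\ref{prop:round}. Choose small disjoint closed intervals $J_1,\dots,J_r\subset\Int I\setminus I_*$ around the critical values.

\step{1} We embed disjoint copies $N_i$ of \eqref{eq:N}.

Since $G_0$ is dense in $\PSL(2,\R)$, there are elements $g_i\in\Gamma$ that send the closed arcs $S^1\setminus\Int J_i$ onto disjoint arcs in $\Int I_*$. The element $g_i^{-1}\gamma g_i$ acts by a diffeomorphism $\psi_i$ supported in $\Int J_i$. Being conjugate to $v$, it moves points in both directions.

In $B\setminus\Int A$, choose disjoint copies $O_i$ of $S^1\times D^{n-2}$, each attached to $\partial A$ along a disk, whose cores represent $g_i^{-1}\gamma g_i$ relative to the base point in $A$. The bundle $E|_{O_i}$ contains the suspension of $\psi_i$ with fiber $J_i$. It is attached to the side of $f^{-1}(J_i)$, as in \eqref{eq:N}.

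A longitude of $\partial O_i$ is freely homotopic to the circle factor of $\partial A$, by a homotopy along which the base point has holonomy $g_i$. As $\dim B\ge5$, we can realize these homotopies by disjoint embedded annuli, with interiors outside $A$ and all the $O_j$.

Lift the $i$-th annulus to the leaf through the top endpoint of $J_i$ if the critical circle is thin from below, and through the bottom endpoint otherwise. The lift arrives at $\partial A\times\{t_i\}$ with $t_i\in \Int I_*$, and the values $t_i$ are distinct. By Prop.~\ref{prop:round}(2), we can cap it with an embedded disk in $f^{-1}(t_i)$. This gives a leafwise disk bounded by the longitude. Thicken it inside its leaf to a $2$-handle $P_i$. Being simply connected, $P_i$ extends to a foliated product $P_i\times J_i'$ for a sufficiently short interval $J_i'$.

We obtain the disjoint sets $N_i$. Apply Lemma~\ref{lem:remove} in each of them. The result is a nonsingular cooriented foliation $\F$ of $M$. Its positive normal field is homotopic to $\nu_f$, hence to $\nu$.

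\step{2} We show that a suspension carries $M$.

Let $B'\subset B$ be the complement of an open regular neighborhood of the union of $A$, the $O_i$ and the thickened annuli. This union has a spine of dimension at most two. So $B'$ is connected and $\pi_1(B')=\Pi\times\Gamma$. On $E'=E|_{B'}$, the foliation $\F$ is the original suspension.

By Lemma~\ref{lem:remove}(1), $M$ is carried by the complement of the sets $N_i\setminus\partial_vN_i$. On this complement, the foliation has not been changed. What remains of $W$ consists of regular levels of $f$, some of them with a neighborhood of a properly embedded $2$-disk removed. The levels are simple, and the disks have codimension at least three. So leafwise paths in these levels can be pushed into the remaining part of $\partial A\times I$.

Thus $M$ is carried by the part $E_0$ of $X$ outside the sets $N_i\setminus\partial_vN_i$. Each leaf $\widehat B$ of $E$ is a covering of $B$. Both $E_0\cap\widehat B$ and $E'\cap\widehat B$ are complements in $\widehat B$ of neighborhoods of complexes of dimension at most two. Hence both are connected and have the fundamental group of $\widehat B$. It follows that $E'$ carries $E_0$, and therefore $M$.

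\step{3} We conclude.

The action of $\pi_1(B')=\Pi\times\Gamma$ has dense orbits by Lemma~\ref{lem:G0}. It is locally rigid and infinitesimally rigid by Thm.~\ref{thm:group}(3). The theorem now follows from Prop.~\ref{prop:criterion}.
\end{proof}

\end{document}
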